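\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
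\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\title{Finiteness of totally geodesic submanifolds in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed real-analytic Riemannian $n$-manifold of negative curvature.
We show that all but finitely many of its complete totally geodesic submanifolds of dimension at least $2$ are locally symmetric.
If $M$ has infinitely many maximal closed totally geodesic submanifolds of dimension $k\geq\min(9,n/2)$, then $M$ itself is an arithmetic locally symmetric space.
In the same range of dimensions, the closure of a totally geodesic submanifold is again one.
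For analytic metrics this proves two conjectures of Filip, Fisher and Lowe when $k\geq 9$, in every codimension, and for all $k$ when $n=4$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected real-analytic Riemannian manifold of dimension $n\geq 3$ and negative sectional curvature.
A \emph{geodesic submanifold} is a connected, complete, immersed, totally geodesic submanifold of dimension at least $2$; two of them are identified if they have the same tangent planes.
A closed one is \emph{maximal} if it is proper and lies in no larger proper closed geodesic submanifold.
Our principal result is the following.

\begin{theoremintro}\label{thm:main}
Suppose that $M$ contains infinitely many maximal closed geodesic submanifolds of dimension $k\geq \min(9,n/2)$.

Then $M$ is a locally symmetric space of rank one, and it is arithmetic.
\end{theoremintro}

\noindent Filip, Fisher and Lowe \cite{FFL} proved this for hypersurfaces, and in \cite[\S4.2]{FFL} they conjectured it for every $k\geq2$.
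To our knowledge, no case of codimension greater than one was known.

\subsubsection*{Remarks}
\leavevmode
\begin{enumerate}
\item Call $k\geq 2$ \emph{admissible} if there is no $l\in\{2,4,8\}$ with $k\leq l<n/2$.
We prove Theorem~\ref{thm:main}, and Theorem~\ref{thm:closure} below, for all admissible $k$.
This covers $k\geq 9$ for all $n$, $k\geq 5$ for $n\leq 16$, $k\geq 3$ for $n\leq 8$, and every $k$ for $n\leq 4$.
\item We do not decide the conjecture for the other values of $k$, and we use analyticity throughout.
For those $k$, Theorem~\ref{thm:trichotomy} confines any failure to families that resemble the complex, quaternionic or octonionic lines in a hyperbolic space.
\item Once $M$ is known to be locally symmetric, arithmeticity follows from \cite{BFMS1,BFMS2} in the real and complex hyperbolic cases, and from \cite{Corlette,GS} in the others.
\end{enumerate}

One finiteness statement holds with no condition on the dimension and no maximality.

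\begin{theoremintro}\label{thm:symmetric}
All but finitely many geodesic submanifolds of $M$ are locally symmetric, and the exceptions are closed.
\end{theoremintro}

\noindent For instance, $M$ has only finitely many totally geodesic surfaces of non-constant curvature.

In a closed locally symmetric space of rank one, the closure of a geodesic submanifold is a closed geodesic submanifold.
This is due to Shah \cite{Shah} in constant curvature, and Payne \cite{Payne} deduced the general case from Ratner's theorem \cite{Ratner}.
The second conjecture in \cite[\S4.2]{FFL} asks for a version in variable curvature.
It was established there for hypersurfaces, under restrictions on $n$.

\begin{theoremintro}\label{thm:closure}
Let $N\subset M$ be a geodesic submanifold of dimension $k\geq\min(9,n/2)$ which is not closed.
Then its closure is a closed, locally symmetric geodesic submanifold.
\end{theoremintro}

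Finally, Cartan's axiom of planes characterizes constant curvature by asking for a geodesic submanifold through every tangent $k$-plane.
Asking for one through every tangent \emph{vector} turns out to characterize all the rank one geometries.

\begin{theoremintro}\label{thm:dense}
If $M$ is not locally symmetric, then the unit vectors tangent to proper geodesic submanifolds form a compact subanalytic subset of codimension at least $2$ in the unit tangent bundle.
\end{theoremintro}

Other work that follows \cite{FFL} treats magnetic hypersurfaces \cite{MRT} and graphs in $M\times M$ \cite{Hanson}.
Zhang \cite{Zhang} constructs non-algebraic Anosov flows with infinitely many invariant submanifolds, so hyperbolicity alone cannot account for results of this kind.

\subsubsection*{Proof Outline}
As in \cite{FFL}, the starting point is that the planes tangent to geodesic submanifolds form a tame set.
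Apart from finitely many closed ones, the submanifolds therefore move in families.
For hypersurfaces, a dimension count shows that such a family reaches every tangent vector, and \cite{FFL} concludes with the frame flow and Cartan's theorem.
In higher codimension a family may sweep out only a small singular subset of the unit tangent bundle.

So we first study arbitrary compact subanalytic sets invariant under the geodesic flow.
They have odd dimension, their regular part has a local product structure, and they contain periodic orbits (Theorem~\ref{thm:invariant} and Corollary~\ref{cor:periodic}).
Zeghib \cite{Zeghib} obtained results of this nature for compact invariant $C^1$ submanifolds.
Our use of the global product structure on the space of geodesics is in the spirit of his work, and dimension theory takes care of the singularities.

There are then two kinds of families.
If the members share geodesics, the Wronskian of two infinitesimal deformations is a nonzero Killing field, and we show that each member lies in a strictly larger symmetric geodesic submanifold.
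If they do not, we show that the unit tangent sphere $S^{k-1}$ of a member can be contracted within the family, as a Hopf fiber can.
This makes the members symmetric and $S^{k-1}$ parallelizable, which is the source of the numbers $2,4,8$.
These arguments already give Theorem~\ref{thm:symmetric}, and Theorems~\ref{thm:main} and~\ref{thm:closure} for $k\geq9$ or $k>n/2$.

Theorem~\ref{thm:dense} and the borderline dimensions require one more step, for a family of the second kind that fills the unit tangent bundle.
There we use Gromov's theory of rigid structures, following the strategy of Benoist, Foulon and Labourie \cite{BFL}, to show that the Anosov splitting is analytic.

\section{Preliminaries from dynamics}\label{sec:dynamics}

\paragraph{Outline of section}
We fix notation and list standard facts in \S\ref{ssec:flows}.
The results on invariant subanalytic sets, which do not involve geodesic submanifolds, are proved in \S\ref{ssec:invariant}.

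\subsection{The geodesic flow and its flag extensions}\label{ssec:flows}

\subsubsection{Setup}
Write $M=\Gamma\backslash\tM$, and let $\pi\colon UM\to M$ be the unit tangent bundle.
Let $g_t$ be the geodesic flow, $X$ its generator, $\lambda$ the Liouville form, and $TUM=E^s\oplus\R X\oplus E^u$ the Anosov splitting.
Each leaf of the stable and unstable foliations $W^s,W^u$ is an analytic submanifold \cite{BV}.
``Invariant'' means invariant under $g_t$, unless stated otherwise.

We use the same letter for a subset of $UM$ and its preimage in $U\tM$.
A vector $v\in U\tM$ has forward and backward endpoints $v^+,v^-\in\partial\tM$.
For an invariant set $A$ we write $(\xi,\eta)\in A$ if $(\xi,\eta)=(v^+,v^-)$ for some $v\in A$.
If $\gamma_i\in\Gamma$, $t_i\to+\infty$ and $\gamma_i^{-1}g_{t_i}v\to w$, then
\begin{equation}\label{eq:ns}
\gamma_i\to v^+\text{ on }\partial\tM\setminus\{w^-\},\qquad
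\gamma_i^{-1}\to w^-\text{ on }\partial\tM\setminus\{v^+\},
\end{equation}
locally uniformly.

\subsubsection{Flags}\label{sssec:flags}
Let $F_kM$ be the bundle of pairs $(v,\Pi)$, where $\Pi$ is a tangent $k$-plane and $v\in\Pi$ is a unit vector, and let $p\colon F_kM\to UM$ be the projection.
Parallel transport lifts $g_t$ to $F_kM$, acting isometrically between the fibers of $p$.
The lifted flow has continuous stable and unstable foliations with uniformly smooth leaves, which project diffeomorphically to the leaves in $UM$, and the induced holonomies between fibers are isometries \cite{Brin}, \cite[\S4]{Pesin}.
We keep the notation $g_t,X,E^s,E^u,W^s,W^u$ on $F_kM$.
Note that $dp$ is injective on $E^s\oplus\R X\oplus E^u$, and that every point over a periodic orbit is recurrent.

\subsubsection{Definable sets}\label{sssec:definable}
A set or map is \emph{definable} if it is globally subanalytic.
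We use the following facts \cite{BM,vdDM,Tamm}.
First-order constructions preserve definability.
A nonempty definable set $S$ has finitely many components, and its frontier $\Fr S=\overline S\setminus S$ has smaller dimension.
The points where a definable set or map is not analytic form a definable set of smaller dimension, and a definable $C^\infty$ map is analytic.
For disjoint definable manifolds $S,S'$ with $\dim S'<\dim S$, the points of $S'$ where Whitney's conditions (a) and (b) fail form a definable set of dimension less than $\dim S'$.
A compact definable set is triangulable, and nearby points in it are joined by short piecewise analytic arcs in it \cite[Thm.~6.10]{BM}.

We write $A^\circ$ for the set of points near which $A$ is an analytic manifold of dimension $\dim A$.
All these constructions take invariant sets to invariant sets.

\subsubsection{Topological dimension}
For arbitrary sets, $\dim$ is the covering dimension \cite{HW}.
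A countable union of compact sets of dimension at most $r$ has dimension at most $r$.
A subset of a connected $q$-manifold has empty interior if its dimension is at most $q-1$, and connected complement if its dimension is at most $q-2$.
Adding a point to a nonempty set does not raise its dimension.

\begin{lemma}[Slices of a submanifold]\label{lem:slices}
Let $W$ be $W^s$ or $W^u$, on $UM$ or $F_kM$, with tangent bundle $E$.
Let $S$ be an analytic submanifold, $w\in S$, and $r=\dim(T_wS\cap E)$.
For $v\in S$ near $w$, the slice $S\cap W_{loc}(v)$ is contained in an $r$-disc $D(v)\subset W_{loc}(v)$ which depends continuously on $v$ in the $C^1$ topology.
Moreover $D(v)\subset S$ in each of the following cases:
\begin{enumerate}[(i)]
\item $TS\cap E$ has dimension $r$ everywhere near $w$;
\item $S\subset UM$ and $\dim (S\cap W_{loc}(v))=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose analytic functions vanishing on $S$ whose differentials are independent on $E(w)$ and cut out $T_wS\cap E$.
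Let $D(v)$ be their zero set in $W_{loc}(v)$.
In a small box, it is a graph over a fixed ball in $T_wS\cap E$.
In case (i), Peano's theorem lifts segments in this ball to curves in $S$ that start at $v$ and are tangent to $TS\cap E$.
The flow contracts these curves in the appropriate time direction, so they lie in $W(v)$, and they fill $D(v)$.
In case (ii), $S$ contains an open subset of the connected analytic manifold $D(v)$.
\end{proof}

An invariant submanifold $S$ of dimension $2q+1$ is \emph{split} if $TS\cap E^s$ and $TS\cap E^u$ have dimension $q$ everywhere.
By (i) and transversality, it then has a \emph{local product structure}: for $v,v'\in S$ near a given point of $S$, the local weak stable leaf of $v$ meets $W^u_{loc}(v')$ at a point of $S$.

\subsection{Invariant definable sets}\label{ssec:invariant}

\subsubsection{Setup}
For a compact invariant set $C\subset UM$ define
\[
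u(C)=\max_{\eta}\ \dim\{\xi:(\xi,\eta)\in C\},\qquad
\cS(C)=\{v^+: d(g_tv,C)\to0\text{ as }t\to+\infty\}.
\]
Thus $u(C)$ is the largest dimension of an unstable slice of $C$, and $u(\emptyset)=-1$.

\begin{lemma}[Dimension of the stable set]\label{lem:dimension}
We have $\dim\cS(C)\leq u(C)$.
\end{lemma}

\begin{proof}
Let $r=u(C)\geq 0$.
A \emph{$\rho$-component} of a subset of an unstable leaf is a class of points joined by chains in the subset with steps of leafwise length at most $\rho$.
Cover $UM$ by small compact foliation boxes $K_1,\dots,K_N$ for $W^u$.
The intersection of $C$ with a plaque has dimension at most $r$.
It is therefore covered by $r+1$ finite families of arbitrarily small open sets, with disjoint closures within each family \cite{Ostrand}.
These covers persist for nearby plaques and for points near $C$.
So for each $\delta>0$ there is $\delta'\in(0,\delta)$ with this property: in any leaf, the points of $K_i$ within $\delta'$ of $C$ are covered by $r+1$ sets whose $\delta'$-components have diameter at most $\delta$.

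Put $\delta_1=1$, $\delta_{i+1}=\delta_i'/10$ and $\ve=\delta_{N+1}$.
Fix a leaf, and let $F_{i0},\dots,F_{ir}$ be the sets obtained for $K_i$ and $\delta_i$.
We claim that the $\ve$-components of $\bigcup_{i'\geq i}F_{i'j}$ have diameter at most $2\delta_i$.
By descending induction on $i$, an $\ve$-chain moves at most $2\delta_{i+1}+2\ve<\delta_i'$ between consecutive visits to $F_{ij}$.
All its visits thus lie in one $\delta_i'$-component, and its diameter is at most $\delta_i+6\delta_{i+1}\leq2\delta_i$.

Now take $i=1$ and thicken the components by $\ve/2$.
In every leaf, the points within $\ve$ of $C$ have an open cover of multiplicity at most $r+1$ and mesh at most $3$.
Pull these covers back by $g_{t}$ for large $t$.
It follows that a compact subset of a leaf has dimension at most $r$ if its forward orbit stays within $\ve$ of $C$ after some time.
Countably many such compact sets, embedded in $\partial\tM$ by $v\mapsto v^+$, cover $\cS(C)$.
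\end{proof}

The map $v\mapsto v^+$ is injective on a small $C^1$ disc whose tangent spaces meet $E^s\oplus\R X$ trivially.
Hence for every $C^1$ submanifold $S\subset C$ and $v\in S$,
\begin{equation}\label{eq:rank}
\dim\big(\text{image of }T_vS\text{ in }T_vUM/(E^s\oplus\R X)\big)\leq u(C).
\end{equation}

\begin{theorem}[Structure of invariant sets]\label{thm:invariant}
Let $A\subset UM$ be nonempty, compact, invariant and definable.
Then $\dim A=2q+1$ with $q=u(A)$, the manifold $A^\circ$ is split, and $\dim\cS(A)\leq q$.
\end{theorem}

\begin{proof}
Let $d=\dim A$ and $q=u(A)$.
It suffices to prove $d\geq 2q+1$.
Indeed, \eqref{eq:rank} then gives $\dim(TA^\circ\cap E^s)\geq d-1-q\geq(d-1)/2$.
The same argument for $-A$ gives $\dim(TA^\circ\cap E^u)\geq(d-1)/2$, so equality holds throughout.

We use induction on $d$, and suppose that $d\leq 2q$.
Let $A_1=A\setminus A^\circ$.
Let $A_2$ be the closure of the set of points of $A_1$ where $A_1$ is not an analytic $(d-1)$-manifold, or where Whitney's conditions fail for $(A^\circ,A_1)$.
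Then $\dim A_j\leq d-j$, so by induction $u(A_1)\leq q-1$ and $u(A_2)\leq q-2$.

\step{Step 1: the largest slices.}
Let $B$ be the set of $v\in A^\circ$ such that $A\cap W^u(v)$ has dimension $q$ in every leafwise neighborhood of $v$.
It is nonempty because $u(A_1)<q$.
Let $w\in A^\circ\cap\overline B$.
By Lemma~\ref{lem:slices}, semicontinuity and \eqref{eq:rank}, we have $\dim (T_wA\cap E^u)=q$.
By Lemma~\ref{lem:slices}(ii), each $b\in B$ near $w$ lies in an unstable $q$-disc of uniform size contained in $B$.
In particular $w\in B$, so $B$ is closed in $A^\circ$.

Near $w$ equality holds in \eqref{eq:rank}, so $TA\cap E^s$ has constant dimension $d-1-q$, and Lemma~\ref{lem:slices}(i) applies to it.
By transversality in $A^\circ$, there is a neighborhood $O$ of $w$ such that
\begin{equation}\label{eq:product}
(v^+,b^-)\in B\qquad\text{for all }v\in A\cap O,\ b\in B\cap O.
\end{equation}
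Fix an open unstable $q$-disc $D$ with compact closure in $B$.
Let $\eta$ be its backward endpoint and $D^+$ its set of forward endpoints.

\step{Step 2: forward orbits from $D$ do not accumulate on $A_1\setminus A_2$.}
Suppose $v\in D$ and $v_i=g_{t_i}v\to w\in A_1\setminus A_2$.
Take a chart at $w$ in which $A_1$ is a linear subspace, and let $\rho$ be the Euclidean distance to it.
Minimize $\rho(x)+|x-v_i|^2$ over the part of $g_{t_i}\overline D$ in a closed unstable ball of fixed small radius about $v_i$.
For large $i$ this ball misses $g_{t_i}\partial D$.
A minimizer $x_i$ satisfies $|x_i-v_i|^2\leq\rho(v_i)\to0$, so it is an interior point.
Also $\rho(x_i)>0$, because $x_i\in A^\circ$.
Hence the restriction of $d\rho$ to $T_{x_i}(g_{t_i}D)$ tends to zero.

Pass to a subsequence along which $T_{x_i}A\to T$, $\nabla\rho(x_i)\to\nu$ and $T_{x_i}(g_{t_i}D)\to T'$.
Whitney's conditions give $T=T_wA_1\oplus\R\nu$.
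So the $q$-dimensional space $T'\subset E^u$ lies in $T\cap\nu^\perp=T_wA_1$.
This contradicts \eqref{eq:rank} for $A_1$.

Let $G=D^+\setminus\cS(A_2)$.
By Lemma~\ref{lem:dimension} it is dense in $D^+$, and for $q\geq2$ it remains connected after removing any point.
We have shown that every orbit with forward endpoint in $G$ accumulates at a point of $B$.

\step{Step 3: propagation.}
For any $\eta'$, the set $\{\xi:(\xi,\eta')\in B\}$ meets $G\setminus\{\eta'\}$ in a relatively open and closed subset.
It is closed because a limit geodesic lies in $A$ and accumulates in $B$, hence lies in $A^\circ$, hence in $B$.
To see that it is open, note that the asymptotic geodesics $(\xi,\eta)$ and $(\xi,\eta')$ enter some neighborhood $O$ as in \eqref{eq:product} together.
For $\xi'\in D^+$ near $\xi$ the geodesic $(\xi',\eta)$ enters it as well, so $(\xi',\eta')\in B$.

\step{Step 4: conclusion.}
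Let $v\in D$ with $\xi=v^+\in G$, and let $\gamma_i^{-1}g_{t_i}v\to w\in B$ with $t_i\to+\infty$.
Suppose first that every $b\in B\cap O$ has $b^-=w^-$.
Then $\gamma_i^{-1}\eta=w^-$ for large $i$.
So the stabilizer of $\eta$ in $\Gamma$ is infinite cyclic, and $\xi$ is its other fixed point.
This happens for at most one $\xi$.
If $q=1$, then $d=2$ and it would happen for every $\xi\in G$; hence $q\geq2$.

For any other $\xi\in G$, take $b\in B\cap O$ with $b^-\neq w^-$ and put $\eta_i=\gamma_ib^-$.
Then $(\xi,\eta_i)\in B$ by \eqref{eq:product}, and $\eta_i\to\xi$ by \eqref{eq:ns}.
Step 3 gives $(\xi',\eta_i)\in B$ for all $\xi'\in G\setminus\{\eta_i\}$.
In the limit, $(\xi',\xi)\in A$ for all $\xi'\in G\setminus\{\xi\}$.
Since $A$ is closed, it contains every geodesic with both endpoints in $D^+$.
Thus $d\geq2q+1$, a contradiction.
\end{proof}

\begin{corollary}[Periodic orbits]\label{cor:periodic}
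Every nonempty invariant definable set $S\subset UM$ contains a periodic orbit.
\end{corollary}

\begin{proof}
Let $A=\overline S$ have dimension $2q+1$, and let $A_1$ be the closure of $A\setminus(S\cap A^\circ)$.
Then $\dim\cS(A_1)<q$.
So some $v$ in an unstable $q$-disc of $A$ has $\gamma_i^{-1}g_{t_i}v\to w\notin A_1$ with $t_i\to+\infty$.
Take small disjoint compact neighborhoods $O^\pm$ of $w^\pm$.
The geodesics of $A$ in $O^+\times O^-$ lie in $S$ and form a compact product $D^+\times D^-$.
Moving $v$ along its orbit and by $\Gamma$, we may assume that $v^\pm$ is interior to $O^\pm$.

By \eqref{eq:ns}, for large $i$ the element $\gamma=\gamma_i$ satisfies $\gamma^{\pm1}O^\pm\subset O^\pm$, and $\gamma^{-1}v^\pm\in D^\pm$.
For $\xi\in D^+$ we have $(\xi,\gamma^{-1}v^-)\in A$, so $(\gamma\xi,v^-)\in A$ and $\gamma\xi\in D^+$.
Likewise $\gamma^{-1}D^-\subset D^-$.
The axis of $\gamma$ therefore belongs to $D^+\times D^-$.
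\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{Proof outline}

\subsubsection{Leaves and families}
For $2\leq k\leq n$, let $Z_k\subset\Gr_k(TM)$ be the set of planes $\Pi$ such that $\exp(\Pi)$ has zero second fundamental form in a ball of small fixed radius about the base point.
It is compact and definable; compare \cite[\S3.2]{FFL}.
By analyticity, each lift of such a plane is tangent to a complete totally geodesic submanifold $L_\Pi\subset\tM$, which we call a \emph{leaf}.
We identify a leaf with its set of tangent planes when convenient.
The geodesic submanifolds of dimension $k$ are the images of the leaves, and they partition $Z_k$.

A set $Z\subset Z_k$ is \emph{saturated} if it is a union of geodesic submanifolds, or equivalently if
\[
UZ=\{(v,\Pi)\in F_kM:\Pi\in Z\}
\]
is invariant.
The constructions in \S\ref{sssec:definable} commute with $Z\mapsto UZ$, so they preserve saturation.
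A \emph{family} is a connected saturated definable subset of $Z_k$ which is an analytic submanifold.
Thus $Z_k$ is a finite union of families.
The frontier of a family $Z$ is a finite union of families $Z'$ such that $(Z,Z')$ satisfies Whitney's conditions.

A family is of \emph{Hopf type} if $\dim Z>k$ and $\dim p(UZ)=\dim UZ$.

\subsubsection{Main steps in the proof}
All four theorems follow from the next statement; see \S\ref{ssec:last}.

\begin{theorem}[Trichotomy]\label{thm:trichotomy}
Let $Z\subset Z_k$ be a family.
\begin{enumerate}[(a)]
\item If $\dim Z=k$, then $Z$ is a single closed geodesic submanifold.
\item If $Z$ is of Hopf type, then its leaves are symmetric, $k\in\{2,4,8\}$, and $\dim UZ\geq4k-1$.
If moreover $M$ is not locally symmetric, then $\dim UZ\leq 2n-3$.
\item If $\dim p(UZ)<\dim UZ$, then every leaf of $Z$ is symmetric and is properly contained in a symmetric leaf.
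\end{enumerate}
\end{theorem}

\noindent Part (a) is immediate, since $\Fr Z$ is saturated of dimension less than $k$, hence empty.
After a preparation in \S\ref{ssec:moving}, we prove the first sentence of (b) in \S\ref{ssec:hopf}, part (c) in \S\ref{ssec:sharing}, and the second sentence of (b) in \S\ref{ssec:full}.

\subsection{Moving a leaf}\label{ssec:moving}

The following extends Hermann's observation \cite{Hermann} that totally geodesic fibers of a Riemannian submersion are isometric.

\begin{lemma}[Nearby leaves are isometric]\label{lem:transport}
For every $\ve>0$ there is $\delta>0$ with the following property.
If $\Pi,\Pi'$ are lifts of planes in $Z_k$ with $d(\Pi,\Pi')<\delta$, then some isometry $f\colon L_\Pi\to L_{\Pi'}$ satisfies $d(df(v),v)<\ve$ for all unit vectors $v\in\Pi$.
\end{lemma}

\begin{proof}
Join the planes by a short piecewise analytic arc $\Pi_s$ in $Z_k$.
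Choose orthonormal frames $e_s\colon\R^k\to\Pi_s$ forming a path of comparable length, and put $f_s=\exp\circ\, e_s$.
Write $\partial_sf_s=df_s(\tau_s)+J_s$ with $J_s$ normal to the leaf.
As the arc is short, the flow $\psi_s$ of $-\tau_s$ is defined and $C^1$-close to the identity near $0\in\R^k$.
The maps $f_s\circ\psi_s$ move with normal velocity, and the second fundamental forms vanish, so the induced metric does not depend on $s$.
We obtain a local isometry from $L_\Pi$ to $L_{\Pi'}$.
It extends to a global one because both leaves are complete, simply connected and analytic.
\end{proof}

\begin{corollary}[Isometry group of a leaf]\label{cor:isom}
Let $Z$ be a family.
All leaves of $\overline Z$ are isometric to a single manifold $L$, on which $H=\Isom(L)$ acts cocompactly.
One of the following holds:
\begin{enumerate}[(i)]
\item $L$ is a symmetric space;
\item $H$ is discrete;
\item $U\overline Z\to\overline Z$ has a continuous section $\sigma$ preserved by all isometries of the leaves, and every recurrent point of $U\overline Z$ is a value of $\pm\sigma$.
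\end{enumerate}
\end{corollary}

\begin{proof}
Any two points of the compact connected set $\overline Z$ are joined by a $\delta$-chain with a bounded number of steps.
By Lemma~\ref{lem:transport}, the corresponding pointed leaves are isometric after moving the base point a bounded distance.
This proves the first sentence.

By \cite[Thm.~1.1]{CM}, a proper geodesically complete CAT(0) space whose isometry group acts cocompactly, without a fixed point at infinity, is a product of a symmetric space, a Euclidean space, and a space with totally disconnected isometry group.
Since $L$ is negatively curved and $H$ is a Lie group, either (i) or (ii) holds, or $H$ fixes a point of $\partial L$.
In the last case the fixed point is unique, by cocompactness.
Let $\sigma$ be the field of unit vectors pointing to it, which is continuous on $\overline Z$ by Lemma~\ref{lem:transport}.
The function $\langle v,\sigma\rangle$ is strictly decreasing along all orbits other than those of $\pm\sigma$.
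\end{proof}

\subsection{Families of Hopf type}\label{ssec:hopf}

\subsubsection{Setup}
Let $Z$ be of Hopf type and $I=U\overline Z$.
By Theorem~\ref{thm:invariant} we have $\dim UZ=2q+1$, and $q\geq k$ because $\dim Z>k$.
Let $A=p(I)$.
Let $A_1$ be the union of $A\setminus A^\circ$, of $p(U\Fr Z)$, and of the image of the set where $p|_{UZ}$ is not an immersion.
It is compact, invariant and definable, with $\dim A_1<\dim A$.
Over $A\setminus A_1$ the map $p|_I$ is a proper local diffeomorphism, so a finite covering.

\begin{lemma}[Splitting]\label{lem:split}
The manifold $UZ\subset F_kM$ is split.
\end{lemma}

\begin{proof}
Let $z\in UZ$ lie over $v\notin A_1$, with $v^+\notin\cS(A_1)$.
Such points are dense, since $\dim\cS(A_1)<q$.
Lift a small stable $q$-disc of $A\setminus A_1$ at $v$ to a disc through $z$.
Along a sequence of times $t_i\to+\infty$ at which $g_{t_i}v$ converges in $A\setminus A_1$, the diameter of the image of the lifted disc tends to zero.
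As holonomies are isometric, this disc lies in $W^s(z)$.
By continuity of $E^s$, we get $\dim(TUZ\cap E^s)\geq q$ everywhere.
The flip $v\mapsto -v$ gives the same for $E^u$.
\end{proof}

\subsubsection{Planes at infinity}\label{sssec:infinity}
For $z=(v,\Pi)\in F_k\tM$, let $z^+$ and $z^-$ be the weak stable leaves of $(v,\Pi)$ and $(-v,\Pi)$.
Each weak stable leaf has an \emph{endpoint} in $\partial\tM$, and meets the fiber over a fixed point of $\tM$ exactly once.
So these leaves form a compact metrizable space, and $z\mapsto z^\pm$ is continuous.
The pair $(z^+,z^-)$ determines the orbit of $z$.
For a leaf $L$, the set $\Sigma(L)=\{z^+:z\in UL\}$ is a sphere that projects homeomorphically to $\partial L$.
If $L\ne L'$, then $\Sigma(L)$ and $\Sigma(L')$ share at most one point.

Two $k$-dimensional leaves are at distance zero in $\Gr_k(T\tM)$ if and only if their spheres meet.
The ``if'' part is clear.
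Conversely, suppose that tangent planes of distinct leaves $L,L'$ come arbitrarily close.
Their base points subconverge to some $\xi\in\partial L\cap\partial L'$, and the flags pointing to $\xi$ also come arbitrarily close.
They lie in two weak stable leaves with endpoint $\xi$.
The fiberwise distance between two such leaves is constant, so they coincide.

\begin{lemma}[Two-parameter families]\label{lem:two}
Suppose $q=k$, and that $\Fr Z$ is a finite union of closed geodesic submanifolds.
Then $\Fr Z$ is empty.
\end{lemma}

\begin{proof}
Otherwise, take a component $\widetilde Z$ of the preimage of $Z$ in $\Gr_k(T\tM)$, and a leaf $L_1$ of $\Fr Z$ in its closure.
Let $\rho$ be the distance to $L_1$ in $\Gr_k(T\tM)$.
We claim that if $\Pi\in\widetilde Z$ and $\rho(\Pi)$ is small enough, then $\rho\leq\rho(\Pi)/2$ somewhere on $L_\Pi$.

If not, use the cocompact stabilizer of $L_1$ to obtain counterexamples $\Pi_i\to\Pi\in L_1$ in the preimage of $Z$.
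We may assume that $T_{\Pi_i}Z\to T$, and that the directions to $\Pi_i$ from the nearest points of $L_1$ converge to a unit vector $\nu$ normal to $L_1$.
By Whitney's conditions $T$ contains $T_\Pi L_1$ and $\nu$.
Since $\dim Z=k+2$, the space $V=T/T_\Pi L_1$ is a plane.

For a unit vector $v\in\Pi$, the preimage of $T$ in the tangent space of $F_k\tM$ at $(v,\Pi)$ is a limit of tangent spaces of $UZ$.
It is therefore the sum of $\R X$ and $k$-dimensional subspaces of $E^s$ and $E^u$.
It contains $TUL_1$, which is a similar sum with $(k-1)$-dimensional pieces.
So its stable part projects to a line $\ell_v\subset V$, which is continuous in $v$ and satisfies $\ell_v\neq\ell_{-v}$.
A continuous real function on a sphere takes equal values at some antipodal pair, so $v\mapsto\ell_v$ cannot omit any line of $V$.
Choose $v$ so that $\ell_v$ contains the class of $\nu$.
Then every lift of $\nu$ at $(v,\Pi)$ lies in $E^s+TUL_1$.
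Choose unit vectors $v_i\in\Pi_i$ tending to $v$.
For a large fixed $t$ and all large $i$, the plane of $g_t(v_i,\Pi_i)$ is within $\rho(\Pi_i)/2$ of $L_1$.
This proves the claim.

Hence the planes of $\widetilde Z$ whose leaf is at distance zero from $L_1$ form a nonempty open set.
By \S\ref{sssec:infinity} this condition is also closed, so it holds on the whole closure of $\widetilde Z$.
If $\gamma\in\Gamma$ preserves $\widetilde Z$, then $\gamma L_1$ is at distance zero from $L_1$.
Both cover the compact embedded submanifold $\Fr Z$, or a component of it, so $\gamma L_1=L_1$.
Thus the axis of $\gamma$ lies in $L_1$, if $\gamma\ne1$.

But by Corollary~\ref{cor:periodic} there is a periodic orbit in $A\setminus A_1$, and it is covered by a periodic orbit in $UZ$.
This gives a $\gamma$ that preserves $\widetilde Z$ and whose axis is not in $L_1$.
\end{proof}

\begin{proposition}[Dimension and symmetry]\label{prop:hopf}
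The leaves of a family of Hopf type are symmetric, $k\in\{2,4,8\}$, and $q\geq 2k-1$.
\end{proposition}

\begin{proof}
\step{Step 1: reduction.}
Let $Z'$ be one of the families forming $\Fr Z$.
By Lemma~\ref{lem:split} and Whitney's condition (a), $TUZ'\subset E^s\oplus\R X\oplus E^u$.
So $p$ is an immersion on $UZ'$, and $Z'$ is either closed or of Hopf type.
In the second case the conclusions for $Z'$ imply those for $Z$, by Corollary~\ref{cor:isom}.
We may therefore assume that $\Fr Z$ is a finite union of closed geodesic submanifolds.
Then $\cS=\cS(p(U\Fr Z))$ has dimension at most $k-1$, and by Lemma~\ref{lem:two} it is empty if $q=k$.
In all cases
\[
\dim\cS\leq q-2\qquad\text{and}\qquad q\geq2 .
\]

Write $(x,y)\in I$ if $(x,y)=(z^+,z^-)$ for some $z\in I$; this relation is symmetric.
The set $I_y=\{x:(x,y)\in I\}$ is homeomorphic to an unstable slice of $I$, and embeds in $\partial\tM$.
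Call $y$ \emph{good} if its endpoint is not in $\cS$.
In that case the orbits in the slice accumulate, in backward time, at a point of $UZ$.
So the slice lies in $UZ$, and each compact subset of it is eventually carried into a single unstable $q$-disc of $UZ$.
Thus for good $y$ the set $I_y$ is a connected $q$-manifold, in which every compact set is contained in a disc.

\step{Step 2: joining a whole sphere to one point.}
By the local product structure there is $z_0\in UZ$ with $x_0=z_0^+$ and $y_0=z_0^-$ both good.
Let $L$ be its leaf and $\Sigma=\Sigma(L)$, so that $\Sigma\setminus\{y_0\}\subset I_{y_0}$.
Since $q>k-1$, we can choose a good $y\in I_{x_0}$ whose endpoint $\eta$ is not in $\partial L$.

Let $G$ be the set of good $x\in I_{y_0}$ with endpoint different from $\eta$.
It is connected and dense in $I_{y_0}$.
The subset $G\cap I_y$ contains $x_0$ and is closed in $G$.
It is also open.
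Indeed, if $x$ belongs to it, the asymptotic orbits $(x,y_0)$ and $(x,y)$ enter a product neighborhood in $UZ$ together.
The orbit $(x',y_0)$ enters it too, for $x'\in I_{y_0}$ near $x$, and so $(x',y)\in I$.
Hence $G\subset I_y$.
As $\Sigma$ lies in the closure of $G$ and $\eta\notin\partial L$, we conclude that $\Sigma\subset I_y$.

\step{Step 3: the fiber is null-homotopic.}
Parametrize a fiber $S^{k-1}$ of $UL\to L$ as $\{z_x\}_{x\in\Sigma}$, with $z_x^+=x$.
Let $z_x'$ be the point of the orbit $(x,y)$ in $W^s(z_x)$.
For large $t$, the maps $x\mapsto g_tz_x$ and $x\mapsto g_tz'_x$ into the compact polyhedron $I$ are uniformly close, hence homotopic.
Sliding along orbits deforms the second map into the slice $I_y$, where it contracts.
So the fiber of $I\to\overline Z$ is null-homotopic in $I$.

The vector bundle on $I$ with fiber $\Pi\cap v^\perp$ restricts to $TS^{k-1}$, which is therefore trivial.
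The only parallelizable spheres of positive dimension are $S^1,S^3,S^7$ \cite{BottMilnor,Kervaire}, so $k\in\{2,4,8\}$.

Now consider the alternatives in Corollary~\ref{cor:isom}.
In case (iii), the section makes $\pi_{k-1}(S^{k-1})\to\pi_{k-1}(I)$ injective, which is false.
In case (ii), the isometry in Lemma~\ref{lem:transport} is unique for small $\ve$.
So the pairs $(\Pi,f)$, with $\Pi$ a lift of a plane of $\overline Z$ and $f\colon L_\Pi\to L$ an isometry, form a covering space of $\overline Z$.
On the corresponding cover of $I$, the map $(v,\Pi,f)\mapsto df(v)\in UL$ is continuous and takes fibers homeomorphically to fibers.
The null-homotopy lifts to this cover, whereas a fiber of $UL\simeq S^{k-1}$ is essential.
So (i) holds, and $L$ is symmetric.

\step{Step 4: the bound on $q$.}
For $x\in\Sigma$ let $L_x$ be the leaf of the orbit $(x,y)$.
These leaves are distinct, since $\Sigma(L_x)\cap\Sigma=\{x\}$.
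Hence the sets $\Sigma(L_x)\setminus\{y\}$ are disjoint.
Their union is a closed subset of $I_y$, and a bundle over $\Sigma$ with fiber $\R^{k-1}$ and section $\Sigma$.
So $q\geq2k-2$.
If equality held, invariance of domain would make this union all of $I_y$.
Then $\Sigma$ would be a retract of $I_y$, although it is null-homotopic there.
\end{proof}

\subsection{Families whose leaves share geodesics}\label{ssec:sharing}

\subsubsection{Setup}
Suppose that $\dim p(UZ)<\dim UZ$.
Let $I'\subset UZ$ be the set where $p|_{UZ}$ has maximal rank and takes values in $(p(U\overline Z))^\circ$.
It is open, dense, invariant and definable.
Its image $S=p(I')$ is an analytic submanifold, open in $p(U\overline Z)$, and $p\colon I'\to S$ is a submersion with fibers of positive dimension.

\begin{lemma}[Wronskians are Killing fields]\label{lem:wronskian}
The leaves of $Z$ are symmetric.
\end{lemma}

\begin{proof}
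A tangent vector to $Z$ at $\Pi$ determines a normal vector field $J$ along $L=L_\Pi$, namely the normal velocity of the moving leaf.
On each geodesic of $L$ it is the normal part of a Jacobi field, hence itself a Jacobi field.
So for two such fields $J,J'$, the $1$-form on $L$ given by
\[
\omega(v)=\langle\nabla_vJ,J'\rangle-\langle J,\nabla_vJ'\rangle
\]
is constant along geodesics.
In other words, $\omega$ is dual to a Killing field of $L$.

By Corollary~\ref{cor:periodic}, choose $(v,\Pi)\in I'$ over a periodic orbit, with base point $x$.
Let $V\subset\Hom(\Pi,\Pi^\perp)$ be the kernel of $T_\Pi Z\to T_xM$.
The field associated with $\beta\in V$ has $J(x)=0$ and $\nabla J(x)=\beta$.
For a unit vector $v'\in\Pi$, the kernel of $dp$ on $T_{(v',\Pi)}UZ$ is $\{\beta\in V:\beta v'=0\}$.
It has constant positive dimension for $v'$ near $v$.
So we can choose $\beta(v')$ in it smoothly, with $\beta=\beta(v)\neq0$.

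Pick $u\in\Pi\cap v^\perp$ with $\beta u\neq0$, and let $\beta'\in V$ be the derivative of $\beta(\cdot)$ in the direction $u$.
Then $\beta'v=-\beta u$.
The form $\omega$ built from $\beta$ and $\beta'$ vanishes at $x$, and
\[
(\nabla_u\omega)(v)=\langle\beta v,\beta'u\rangle-\langle\beta u,\beta'v\rangle=|\beta u|^2\neq0 .
\]
So a one-parameter group of isometries of $L$ fixes $x$ and moves $v$.
Since $(v,\Pi)$ is recurrent, this excludes (ii) and (iii) in Corollary~\ref{cor:isom}.
\end{proof}

\subsubsection{Parallel fields}
Rescale the metric so that the maximal sectional curvature of the leaves is $-1$.
For $v\in S$ and $w\perp v$, let $w^\pm\in T_vUM$ correspond to the Jacobi field with initial data $(w,\pm w)$.
Let $\cE(v)$ be the space of $w\perp v$ such that $w^+,w^-\in T_vS$ and the parallel translate $w(t)$ along the geodesic $c$ of $v$ satisfies $R(w(t),\dot c)\dot c=-w(t)$.
By analyticity it suffices to require this for $|t|\leq1$, so $\cE$ is definable.
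For $w\in\cE(v)$ we have
\[
dg_t(w^\pm)=e^{\pm t}w(t)^\pm.
\]

Let $L$ be any leaf of $Z$ tangent to $v\in S$.
Then $UL\subset S$ near $v$, so $\cE$ contains the $(-1)$-eigenspaces of the Jacobi operators of $L$.
The corresponding vectors $w^\pm$ come from the two shortest root spaces in the Lie algebra of $\Isom(L)$, which generate it.
By Chow's theorem, short paths from $v$ in $UL$ tangent to $\cE^+\oplus\cE^-$ fill a neighborhood of $v$ in $UL$.

Parallel fields of this kind are the subject of hyperbolic rank rigidity \cite{Hamenstadt,Constantine}.
Here they are given only over $S$.

\begin{proposition}[Integrating the parallel fields]\label{prop:parallel}
For a dense set of $v\in S$ there is a symmetric leaf $Y$ tangent to $v$ such that all sufficiently short paths from $v$ in $S$ tangent to $\cE^+\oplus\cE^-$ stay in $UY$.
\end{proposition}

\begin{proof}
Remove a nowhere dense invariant definable set and pass to a component, so that $\cE$ is an analytic vector bundle of rank $e\geq1$.
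Let $Q\to S$ be its orthonormal frame bundle, with $g_t$ and $X$ lifted by parallel transport.

\step{Step 1: vector fields on $Q$.}
We imitate the Kanai connection \cite{Kanai}.
The bundles $\cE^\pm$ are isotropic for $d\lambda$, and $d\lambda(w_1^+,w_2^-)$ is a fixed nonzero multiple of $\langle w_1,w_2\rangle$.
For sections $y,w,w_1$ of $\cE$, the rule
\[
d\lambda\big(w_1^\pm,(\nabla'_{y^\pm}w)^\mp\big)=d\lambda\big(w_1^\pm,[y^\pm,w^\mp]\big)
\]
therefore defines an invariant partial connection on $\cE$ along $\cE^+\oplus\cE^-$.
Average it with its metric adjoint to obtain a metric one.
For $a\in\R^e$, let $U_a^\pm$ be the vector field whose value at a frame $\phi\in Q$ is the horizontal lift of $(\phi a)^\pm$.
These fields are analytic and definable.
The vertical field of $m\in\mathfrak{so}(e)$ satisfies $[m,U^\pm_a]=U^\pm_{ma}$.

Say that a field $U$ has \emph{weight} $j$ if $(g_t)_*U=e^{jt}U$.
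Thus $U_a^\pm$ has weight $\pm1$.
Let $\fG=\bigoplus_j\fG_j$ be the Lie algebra generated by $X$ and the $U_a^\pm$, graded by weight.
We claim that everywhere on $Q$:
\begin{enumerate}
\item $\fG_j=0$ for large $|j|$;
\item the sum $\R X+\sum_{j\neq0}\fG_j(\phi)$ is direct and projects injectively to $TS$;
\item $\fG_0(\phi)$ projects into $\R X$;
\item $\fG$ annihilates each invariant analytic definable function on an invariant open set.
\end{enumerate}
For given fields and functions, each assertion fails on an invariant definable set.
By Corollary~\ref{cor:periodic} it suffices to check them at a point $\phi$ over a periodic orbit.
Such a point is recurrent and has a precompact orbit in $Q$.
So the value at $\phi$ of a field of weight $j$ has exponential growth rate $j$ if it is nonzero, and the same holds for its projection to $TS$.
Vertical vectors keep their length, and growth rates in $TUM$ are bounded.
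This gives (1) and (2).
A vector in $TUM$ with bounded orbit lies in $\R X$, which gives (3).
Finally, if $f$ is invariant then $(U_a^\pm f)\circ g_t=e^{\mp t}\,U_a^\pm f$, so $U_a^\pm f$ vanishes at recurrent points.

\step{Step 2: a finite-dimensional Lie algebra.}
Write $\pi$ also for the map $Q\to M$.
On a dense open subset of $Q$, the dimensions of the spaces $\fG_j(\phi)$ and $d\pi(\fG(\phi))$ are locally constant.
There $\fG$ spans an involutive distribution.
Let $\cO$ be a small integral manifold through a point $\phi$ over $v$.

Choose fields in $\fG_j$ whose values form a basis of $\fG_j(\phi)$.
Near the orbit of $\phi$, any other field in $\fG_j$ is a combination of these with invariant definable coefficients.
By (4), the coefficients are constant on $\cO$.
Together with (2) and (3), this shows that $\fG$ restricts on $\cO$ to a finite-dimensional graded Lie algebra $\fg$ which frames $T\cO$.
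In the same way, $\fg_0=\R X\oplus\fm$ for a subalgebra $\fm\subset\mathfrak{so}(e)$.

Let $\fn^\pm$ be the subalgebra generated by the $U_a^\pm$.
We have $[U_a^+,U_b^-]\in\fg_0$, and $\fg_0$ preserves the span of the $U_a^+$ and the span of the $U_a^-$.
Induction on the length of brackets shows that $\fn^-\oplus\fg_0\oplus\fn^+$ is stable under all the generators.
So it equals $\fg$.

\step{Step 3: the leaf.}
Let $\fk$ be the subalgebra generated by $\fm$ and the fields $U_a^+-U_a^-$.
All of these are tangent to the fibers of $\pi$.
An iterated bracket of the $U_a^+-U_a^-$ equals the same bracket of the $U_a^+$, plus terms of lower weight.
Hence $\fg=\fk+\R X+\fn^-$, and likewise $\fg=\fk+\R X+\fn^+$.
So $Y_0=\pi(\cO)$ is a submanifold of dimension $r\leq1+\min(\dim\fn^+,\dim\fn^-)$.

Since $X$ is tangent to $\cO$, the projection $\cO\to UM$ takes values in $UY_0$.
By (2), its rank is
\[
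1+\dim\fn^++\dim\fn^-\geq2r-1=\dim UY_0 .
\]
So equality holds throughout, $\fk=\ker d\pi$, and the image of $\cO$ is open in $UY_0$.
Geodesics with initial vectors in this open set remain in $Y_0$ for a while.
The second fundamental form thus vanishes on an open set of vectors, and $Y_0$ is an open piece of a leaf $Y$.
The paths in the statement lift to paths tangent to $\fG$, so they stay in $UY$.

Identify $\cO$ with an open set in a Lie group, so that $\fg$ consists of the left-invariant fields.
Small left translations preserve $\fk$ and $X$.
They descend to local diffeomorphisms of $Y$ which permute the unit vectors $d\pi(X)$.
These vectors form an open subset of $UY$, so the diffeomorphisms are local isometries, and they extend to $Y$.
Thus $\Isom(Y)$ has an open orbit in $UY$.
Its orbits are closed, so it is transitive on $UY$.
Hence $Y$ is two-point homogeneous, and therefore symmetric \cite[\S8.12]{Wolf}.
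\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:trichotomy}(c)}
Let $v$ and $Y$ be as in Proposition~\ref{prop:parallel}.
Every leaf of $Z$ tangent to $v$ lies in $Y$, by the application of Chow's theorem above.
There are infinitely many such leaves, so $\dim Y>k$.
Thus for a dense set of $\Pi\in Z$, the leaf $L_\Pi$ is properly contained in a symmetric leaf.
This condition is closed, because each $Z_l$ is compact and the equation $\nabla R=0$ passes to limits.
\qed

\subsection{Families of Hopf type that fill the unit tangent bundle}\label{ssec:full}

Since $\dim UZ$ is odd, the next statement completes the proof of Theorem~\ref{thm:trichotomy}.

\begin{proposition}[Full families]\label{prop:full}
If a family $Z$ of Hopf type has $\dim UZ=2n-1$, then $M$ is locally symmetric.
\end{proposition}

We rely on two results.
First, $M$ is locally symmetric as soon as $E^s$ and $E^u$ are $C^\infty$ \cite{BFL,BCG}.
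Second, consider an analytic rigid geometric structure of algebraic type on a closed analytic manifold.
Its local Killing fields extend to the universal cover and form a finite-dimensional Lie algebra.
If the automorphism group has a dense orbit, they span the tangent space on a dense open set \cite[\S1.7, \S3.3]{Gromov}; see also \cite{CQ}.

\subsubsection{An analytic foliation}
Let $I=U\overline Z$.
For $z\in UZ$ with forward endpoint outside $\cS(p(U\Fr Z))$, the closed set $I\cap W^s(z)$ lies in $UZ$.
By Lemmas~\ref{lem:split} and~\ref{lem:slices} it is also open in $W^s(z)$, hence equal to it.
Such $z$ are dense, so $I$ is a union of stable leaves, and likewise of unstable leaves.
Holonomies and the flow thus trivialize $I\to UM$ locally, and this map is a finite covering.
Its local sections are uniformly smooth along the weak stable and the unstable foliation.
They are $C^\infty$ by Journ\'e's lemma \cite{Journe}, and analytic because they are definable.

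Since $U\tM$ is simply connected, we may pass to a finite cover of $M$ and take a component of $I$ which is a section.
Then $U\tM$ has a $\Gamma$-invariant analytic foliation by the sets $UL$, where the leaves $L$ are mutually isometric symmetric spaces of dimension $k\in\{2,4,8\}$, with $k<n$.
The Lie algebra $\fh$ of $H=\Isom(L)$ is absolutely simple.
We regard its elements as vector fields on $UL$, and write $a_v\in\fh$ for the transvection along $v\in UL$.
The Killing form of $\fh$ identifies the functional $h\mapsto\lambda(h)(v)$ with a nonzero multiple of $a_v$.

\subsubsection{A geometric structure}
Let $\cF$ be the tangent bundle of the foliation, and $\cV\subset\ker\lambda$ its orthogonal complement for $d\lambda$.
Thus $\cV$ consists of the Jacobi fields normal to $L$.
When $L$ moves with normal velocity $J$, a vector $v\in UL$ moves with velocity $(J,\nabla_vJ)\in\cV$.
This motion is isometric, as in Lemma~\ref{lem:transport}.
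So $\cV$ is a connection with structure group $H$ over the space of leaves.
Its curvature is the tensor $\Omega\colon\Lambda^2\cV\to\cF$ given by the $\cF$-component of the bracket.
On each leaf it comes from an $\fh$-valued $2$-form $\Omega_L$ on the tangent space at $L$ to the space of leaves.

The group $H\times\R$, with $\R$ acting by the flow, is transitive on $UL$.
This reduces the structure group of $\cF$ to the linear isotropy group.
The latter is the product of a compact group and a diagonal one-parameter group with commensurable weights, so it has finite index in its Zariski closure.
Let $\Phi$ be the structure consisting of the splitting $\cF\oplus\cV$, the reduction of $\cF$ to this Zariski closure, and the tensors $\lambda,d\lambda,\Omega$.
It is analytic, invariant, and of algebraic type.

A vector field on $UL$ that preserves the reduction preserves $\lambda$, $d\lambda$ and the stable and unstable bundles of $UL$.
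These define a pseudo-Riemannian metric, so the field is determined by its $1$-jet.
By a dimension count, all such fields belong to $\fh\oplus\R X$.

\begin{lemma}[Rigidity]\label{lem:rigid}
The structure $\Phi$ is rigid.
\end{lemma}

\begin{proof}
Consider the polynomial $P_L(\alpha)=\det(\alpha\circ\Omega_L)$ on $\fh^*\cong\fh$, defined up to a factor.
As $\lambda\circ\Omega=-d\lambda|_\cV$, we have $P_L(a_v)\neq0$.
If $v$ is tangent to the axis of $\gamma\in\Gamma$, then $\Ad\gamma$ preserves $P_L$ up to a factor and fixes $a_v$, so it preserves $P_L$.
So does its hyperbolic part, and therefore $\ad a_v$ annihilates $P_L$.
By density of periodic orbits this holds for all $L$ and all $v\in UL$.
Since the $a_v$ generate $\fh$, the polynomial $P_L$ is $\fh$-invariant.

The subspace $\cF_v^*\subset\fh$ contains a copy of $\mathfrak{sl}_2(\R)$ through $a_v$.
On that copy $P_L$ is a nonzero multiple of a power of the Killing form.
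Consequently $P_L$ vanishes on no hyperplane of $\cF_v^*\otimes\mathbb C$.

By compactness, $\Phi$ is rigid if its stabilizer in $\mathfrak{gl}(T_vUM)$ has finite type for every $v$.
This holds unless the complexified stabilizer contains an element of rank one \cite{GQS}.
Such an element preserves $X$, $\lambda$ and $d\lambda$, so it has the form $y\otimes\iota_yd\lambda$ with $\lambda(y)=0$.
It preserves $\cV$ and the isotropic spaces $\cF\cap E^s$ and $\cF\cap E^u$.
So $y\in\cV\otimes\mathbb C$, and the element acts as zero on $\cF$.
It therefore preserves $\alpha\circ\Omega$ for each $\alpha\in\cF_v^*\otimes\mathbb C$, which means that $\iota_y(\alpha\circ\Omega)$ is a multiple of $\iota_yd\lambda$.
The multiple is linear in $\alpha$, so $P_L$ vanishes on a hyperplane.
This is a contradiction.
\end{proof}

\subsubsection{The Killing fields}
Let $U$ be a Killing field of $\Phi$ on $U\tM$.
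It commutes with the flow and descends to the space of leaves.
Its $\cV$-component is a horizontal lift, and so preserves the reduction of $\cF$.
Hence its $\cF$-component does too, and lies in $\fh\oplus\R X$ on each $UL$.
The flip $v\mapsto-v$ acts on Killing fields, and fixes each leaf.
A field that changes sign under the flip is thus tangent to the leaves, and is a function times $X$.
The function is constant since $\lambda$ is preserved.
So the Killing algebra is $\fg\oplus\R X$, where $\fg$ is the flip-invariant part.
By Gromov's theorem it spans the tangent space on a dense open set $O\subset U\tM$.

Let $v\in O$ be tangent to the axis of some $\gamma\in\Gamma$, and let $L$ be its leaf.
Let $\theta\colon\fg\to\fh$ be the $\cF$-component along $UL$.
Let $\fs\subset\fg$ be the subalgebra of fields tangent to $UL$, at one point or equivalently at all.
The map $\theta$ is $\fs$-equivariant.
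The subalgebra $\theta(\fs)$ is $\Ad\gamma$-invariant, and together with $X$ it spans $T_vUL$.
It therefore contains the expanding and contracting subspaces of $\Ad\gamma$, and so $\theta(\fs)=\fh$.

We claim that $\fg$ is semisimple.
Otherwise it has a nonzero $\Gamma$-invariant abelian ideal $\fr$.
As $d(\lambda(U))=-\iota_Ud\lambda$, we can choose $v$ above so that $\fr(v)\not\subset\ker\lambda$.
The space $\fr(v)$ is invariant under the derivative of the return map at $v$, so it contains $X(v)$.
Then $\theta(\fr\cap\fs)$ is a nonzero abelian ideal of $\fh$, which is absurd.

\subsubsection{The moment map}
Let $\kappa$ be the Killing form of $\fg$, and define $\mu\colon U\tM\to\fg$ by $\kappa(\mu,U)=\lambda(U)$.
This map is analytic, $\Gamma$-equivariant and constant on orbits.
For $U,U'\in\fg$ it satisfies
\begin{equation}\label{eq:moment}
d\mu(U)=[\mu,U],\qquad d\lambda(U,U')=\kappa([\mu,U],U').
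\end{equation}
So for $v'\in O$, the centralizer of $\mu(v')$ is $\{U:U(v')\in\R X\}$.

With $v$ and $L$ as above, it follows that $\mu(v')\in\fs$ for $v'\in UL$ near $v$.
These elements span $\fh'=(\ker\theta)^\perp$.
So $\fh'$ is an ideal of $\fs$, isomorphic to $\fh^*$ as an $\fs$-module.
Suppose that $\theta(\fh')=0$.
Then $\fh'$ is abelian and equals $[\fs,\fh']$, so it consists of nilpotent elements of $\fg$.
A nilpotent element is orthogonal to its centralizer.
But if $U\in\fs$ has $\theta(U)=a_v$, then $U$ centralizes $\mu(v)$ and $\kappa(\mu(v),U)=1$.
Hence $\theta\colon\fh'\to\fh$ is an isomorphism.
The form $\kappa|_{\fh'}$ is a multiple of the Killing form of $\fh$, so $\theta(\mu(v))\in\R a_v$.
Therefore $\ad\mu(v)$ is diagonalizable over $\R$ on $\fg$.

Near $v$ the map $\mu$ takes values in one adjoint orbit, of dimension $2n-2$.
By analyticity, $\ad\mu$ is diagonalizable everywhere, with constant eigenvalues and multiplicities.
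Let $\fg^\pm(v')$ be the sums of its positive and negative eigenspaces at $v'$; both have dimension $n-1$.
By \eqref{eq:moment}, evaluation at $v'$ maps $\fg^+(v')\oplus\fg^-(v')$ isomorphically onto $\ker\lambda$.
So $\mu$ is everywhere a submersion to the same orbit.

Let $\cL\subset\ker\lambda$ be the image of $\fg^+$.
It descends to an invariant analytic subbundle of $TUM$ of rank $n-1$, on which $d\lambda$ vanishes.
The affine spaces $\mu+\fg^+$ foliate the adjoint orbit, and their preimages are tangent to $\cL\oplus\R X$.
The form $\lambda$ is closed on these preimages, so $\cL$ is integrable.
The next lemma and the flip show that $E^s$ and $E^u$ are analytic, which proves Proposition~\ref{prop:full}.

\begin{lemma}[Invariant Legendrian foliations]\label{lem:legendrian}
An invariant integrable analytic subbundle $\cL\subset\ker\lambda$ of rank $n-1$ on $UM$ equals $E^s$ or $E^u$.
\end{lemma}

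\begin{proof}
Put $\cL^s=\cL\cap E^s$ and $\cL^u=\cL\cap E^u$.
The closed sets $\{\dim\cL^s\geq i,\ \dim\cL^u\geq n-1-i\}$ are disjoint and contain all periodic orbits, so one of them is $UM$.
Thus $\cL=\cL^s\oplus\cL^u$, with constant ranks.
Suppose that both are positive.
By Lemma~\ref{lem:slices}(i), the summands integrate to complementary foliations in each leaf of $\cL$.
So the plaques of the induced foliation on the space of geodesics are products in the coordinates $(\xi,\eta)$.

Start at a vector with endpoints $(\xi_0,\eta_0)$.
Take a nonconstant path in its $\cL^s$-leaf, with backward endpoints $\eta_s$, $0\leq s\leq1$.
Its $\cL^u$-leaf is unbounded, since it contains forward images of plaques of uniform size.
So that leaf contains a path whose forward endpoints $\xi_t$, $t\geq0$, accumulate at $\eta_0$.
Let $T\in(0,\infty]$ be the first time at which $\xi_t$ meets $\{\eta_s\}$.
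Subdividing into small squares shows that the geodesics $(\xi_t,\eta_s)$, for $t<T$, form a continuous family in one leaf.
They lift to a continuous family $v(t,s)$ in one leaf of $\cL$.
Then $v(t,\cdot)$ is normal to a horosphere $\mathcal H_t$ centered at $\xi_t$, and $v(\cdot,s)$ is normal to a horosphere $\mathcal H'_s$ centered at $\eta_s$.
These horospheres are tangent and bound disjoint open horoballs.

Take $t_i\to T$ with $\xi_{t_i}\to\eta_s$ for some $s$, and choose $s'$ with $\eta_{s'}\neq\eta_s$.
The vectors $v(t_i,s')$ converge, so $\mathcal H_{t_i}$ converges to a horosphere centered at $\eta_s$.
Its open horoball meets that of $\mathcal H'_s$, a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main}--\ref{thm:dense}}\label{ssec:last}

Write each $Z_k$, $2\leq k\leq n$, as a finite union of families.
Let $N_1,\dots,N_r$ be the families of type (a) in Theorem~\ref{thm:trichotomy}.
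The leaves of all the others are symmetric.
This proves Theorem~\ref{thm:symmetric}.

If $M$ is locally symmetric, Theorems~\ref{thm:main} and~\ref{thm:closure} are the results of \cite{BFMS1,BFMS2,Corlette,GS} and \cite{Payne} quoted in the introduction.
So assume it is not, and let $L\neq\tM$ be a leaf.
Applying part (c) repeatedly, we find a leaf $Y\supset L$ in a family of type (a) or (b), such that $Y=L$ or $Y$ is symmetric.
In particular $Y\neq\tM$.
The compact definable set $\bigcup_{k<n}p(UZ_k)$ is thus covered by finitely many sets of dimension at most $2n-3$.
This proves Theorem~\ref{thm:dense}.

If $Y$ belongs to a family of type (b), its dimension $l\in\{2,4,8\}$ satisfies $4l-1\leq2n-3$, so $\dim L\leq l<n/2$.
Therefore a geodesic submanifold $N$ of admissible dimension either is one of the $N_j$, or is properly contained in a locally symmetric $N_j\neq M$.
If $N$ is closed and maximal, the first case holds.
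So there are only finitely many such $N$, which proves Theorem~\ref{thm:main}.
If $N$ is not closed, the second case holds, and Theorem~\ref{thm:closure} follows from \cite{Payne} applied in $N_j$.
\qed

\section{Examples and Further Directions}

\subsection{Examples}
Let $M$ be a closed quotient of the hyperbolic plane over the complex numbers, the quaternions or the octonions.
The lines over that algebra form a family of Hopf type with $k=2,4,8$ respectively, and $\dim UZ=4k-1$.
So neither the list of dimensions nor the lower bound in Theorem~\ref{thm:trichotomy}(b) can be improved.

The $k$-planes in a real hyperbolic manifold, and the totally real planes in a complex hyperbolic manifold, give families of type (c).
For type (a), \cite[\S4.1]{FFL} constructs analytic metrics with any prescribed positive number of closed totally geodesic hypersurfaces.

\subsection{Directions for Future Work and Conjectures}
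The only families that our arguments do not identify are those of Hopf type with $\dim UZ<2n-1$.
We expect them to be homogeneous in the following sense.

\begin{conjecture}\label{conj:hopf}
Let $Z$ be a family of Hopf type.
There is a closed complex, quaternionic or octonionic hyperbolic manifold $N$ and a finite-to-one continuous surjection $UN\to U\overline Z$ which commutes with the flows and takes lines to leaves.
\end{conjecture}

\noindent To extend \S\ref{ssec:full} to this setting, one needs to know that $\lambda$ is a contact form on $UZ$, and to control $Z$ near its frontier.
The conjecture does not assert that the map comes from a totally geodesic immersion of $N$, and we make no such claim.
Distinct lines of $N$ share no geodesic, so there is no evident reason for the images of concurrent lines to meet.

It would also be of interest to know whether Theorem~\ref{thm:symmetric} holds for $C^\infty$ metrics.

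\end{document}
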